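\documentclass[11pt,reqno]{amsart}
\usepackage{times,amsmath,amssymb,a4wide}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\aff}{aff}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\lin}{lin}

\newtheorem{theorem}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}
\newtheorem{rem}{Remark}
\newtheorem{cor}{Corollary}

\begin{document}

\title{Determining the Smoothed Size of Shadows via Reflections}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Smoothed analyses of the simplex method rest on estimates for the expected size of a two-dimensional projection (a shadow) of a polyhedron in $\R^d$ whose $n$ constraints carry Gaussian noise of standard deviation~$\sigma$. For a plane that is fixed in advance, however, the growth of this quantity has only been located between $\sigma^{-1/2}$ and $\sigma^{-3/2}$. We show that the true exponent of $1/\sigma$ is one. The lower bound comes from a variant of the reflection relations of Kaibel and Pashkovich, which yields shadows with $M$ vertices that survive all perturbations of size about $1/M$. The upper bound is $O(d^{3/2}\sigma^{-1}\log n+d^{3/2}\log^{3/2}n)$, which also improves the dependence on~$d$. For every fixed $d\ge3$ and $\sigma\le 1$, we determine the smoothed shadow size up to powers of $\log n$: it is $\min\{n,\sigma^{-1/2}\}$ for $d=3$ and $\min\{n^{\lfloor d/2\rfloor},\sigma^{-1}\}$ for $d\ge4$.
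\end{abstract}

\maketitle

\section{Introduction}

A \emph{shadow} of a polyhedron $P\subseteq\R^d$ is its orthogonal projection to a two-dimensional linear subspace~$W$. Its vertices correspond to the optimal solutions that one meets while a linear objective function rotates in~$W$. Their number thus governs the running times of parametric linear programming and of the shadow vertex simplex method. For
\[
P=\{x\in\R^d:\ip{a_i}{x}\le1\text{ for all }i\in[n]\}
\]
(with $[n]=\{1,\dots,n\}$), one usually works in the polar picture and counts the edges of the polygon $Q\cap W$, where $Q=\conv\{a_1,\dots,a_n\}$. In the worst case there are exponentially many~\cite{Mur80}, and for fixed~$d$ the maximum has order $n^{\lfloor d/2\rfloor}$~\cite{AZ99}.

Spielman and Teng~\cite{ST04} founded smoothed analysis on the discovery that such examples are fragile. Let $a_1,\dots,a_n$ be independent Gaussian vectors with covariance matrix $\sigma^2\mathrm{Id}$ and means $\bar a_i$ of Euclidean norm at most one. The \emph{smoothed shadow size} $\D(n,d,\sigma)$ is the supremum, over all such means and all planes~$W$, of the expected number of edges of $Q\cap W$. They bounded it by a polynomial in $n$, $d$, and $1/\sigma$, in which $1/\sigma$ has exponent~$6$. Deshpande and Spielman~\cite{DS05} lowered the exponent to~$2$. Up to powers of $\log n$ and terms that do not depend on~$\sigma$, the subsequent bounds are $d^3\sigma^{-4}$ (Vershynin~\cite{Ver09}), $d^2\sigma^{-2}$ (Dadush and Huiberts~\cite{DH20}), and $d^{13/4}\sigma^{-3/2}$ (Huiberts, Lee, and Zhang~\cite{HLZ23}). The last paper also proves a lower bound of order $\min\{\sigma^{-1/2}d^{-1/2}\log^{-1/4}d,\,2^d\}$ with $n=O(d)$.

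These are the best bounds on $\D(n,d,\sigma)$ that we are aware of, and they leave open where in $[\frac12,\frac32]$ the exponent of $1/\sigma$ lies. For $d=2$ it equals $\frac12$ (see~\cite{DGGT16,HLZ23}). Bach and Huiberts~\cite{BH25} reach $\frac12$ in every dimension with a simplex method that draws its plane partly at random. Their result does not apply to a prescribed plane, such as the one of a given parametric linear program.

Our approach starts from an idea in the theory of extended formulations. Generalizing a construction of Ben-Tal and Nemirovski~\cite{BN01}, Kaibel and Pashkovich~\cite{KP11} chain polyhedral relations each of which encodes a reflection. Every link costs two inequalities and may double the number of vertices, and the chain is analyzed by folding points back through the mirrors. To see this at work, consider the parabola $t(t-1)$ over $[0,1]$. Folding at $\frac12$ sends $t$ to $t'=\min\{t,1-t\}$, and we have
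\begin{equation}\label{eq:intro}
t(t-1)=-\tfrac12t'+t'(t'-\tfrac12)\,.
\end{equation}
The last term is a parabola over an interval of half the length. Repeating the step $k$ times gives a description of size $O(k)$ of an inscribed polygonal arc with $M=2^k$ edges (see~\cite{BFMP15,Yar17} for uses of this identity).

A vertex of that arc has distance only about $M^{-2}$ from the line through its neighbors. An argument that compares the perturbed and the unperturbed polygon in the plane, as the one in~\cite{HLZ23} does for a variant of the formulation from~\cite{BN01}, therefore stops at $M\approx\sigma^{-1/2}$. In the higher dimensional space, however, this distance is the product of a convex multiplier and a slack. We will scale the formulation so that both factors are at least about $1/M$. Noise then acts on each of them separately, and since reflections are isometries, the errors of the individual links merely add up. Hence the edges survive up to $M\approx\sigma^{-1}$, even though they may move by much more than $M^{-2}$.

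In Section~\ref{sec:bases} we derive a general criterion for an edge to survive perturbations, and in Section~\ref{sec:fold} we verify it for chains of \emph{folding relations}, which reflect at many parallel mirrors at once (Theorem~\ref{thm:robust}). The resulting polyhedra are close relatives of the deformed products of polygons of Amenta and Ziegler~\cite{AZ99}; the new point is their stability. As a consequence, $\D(n,d,\sigma)$ reaches $\sigma^{-1}$ up to logarithmic factors, both in dimension four and with only $O(\log(1/\sigma))$ constraints (Section~\ref{sec:lower}). In particular, the rate of~\cite{BH25} cannot hold for prescribed planes.

In Section~\ref{sec:upper} we prove that the exponent is not larger than one, by showing
\[
\D(n,d,\sigma)\le700\,d^{3/2}\ln n\,\bigl(\sigma^{-1}+3\sqrt{\ln n}\bigr)\,.
\]
The power $d^{3/2}$ is the one that appears in Borgwardt's average case analysis~\cite{Bor87}. Dimension three turns out to be exceptional. Treating it separately, we obtain the order of $\D(n,d,\sigma)$ for every fixed $d\ge3$ up to powers of $\log n$ (Section~\ref{sec:fixed}). Section~\ref{sec:concl} lists what remains open.

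\section{Shadow Bases}\label{sec:bases}

Throughout, we assume $n>d\ge3$, and $y_i$ denotes the orthogonal projection of $a_i$ to $W^\perp$. We call $a_1,\dots,a_n$ \emph{generic} if any $d+1$ of them are affinely independent and any $d-2$ of the $y_i$ are linearly independent. Gaussian points are generic almost surely.

For a $d$-element set $I\subseteq[n]$, let $\Delta_I=\conv\{a_i:i\in I\}$ and $H_I=\aff\Delta_I$. We say that $I$ is a \emph{shadow basis} if $H_I$ is a hyperplane that has all other points strictly on one side, and $\Delta_I$ meets~$W$. The number of shadow bases is denoted by~$N$.

For generic points, $Q$ is a simplicial polytope. By Carath\'eodory's theorem, the origin does not lie on the boundary (in $W^\perp$) of the convex hull of any set of the~$y_i$. Thus, if $W$ meets $Q$ or a facet of~$Q$, then it meets its relative interior, and the intersection has dimension two or one, respectively. Moreover, each vertex of the shadow of~$P$ is the image of a vertex of~$P$ that maximizes a non-zero objective function from~$W$. By linear programming duality, the $d$ constraints that are tight there form a shadow basis. We record these standard facts.

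\begin{rem}\label{rem:edges}
For generic points, $I\mapsto\Delta_I\cap W$ is a bijection between the shadow bases and the edges of $Q\cap W$. The shadow of~$P$ has at most $N$ vertices.
\end{rem}

Moving the points changes all coefficients of the linear systems that certify a shadow basis. The next result shows that it suffices to control changes of their right-hand sides.

\begin{prop}\label{prop:crit}
Let $\hat a_1,\dots,\hat a_n\in\R^d$ and $\eps,B>0$, and let $I\subseteq[n]$ with $|I|=d$ satisfy the following two conditions.
\begin{enumerate}
\item For each $\nu\in\R^d$ with $\|\nu\|_\infty\le\eps$, there are positive weights $\lambda_i$ ($i\in I$) that sum to one, depend continuously on~$\nu$, and satisfy $\nu+\sum_{i\in I}\lambda_i\hat a_i\in W$.
\item For each $\xi\in\R^n$ with $\|\xi\|_\infty\le B\eps$, there are $w_0<0$ and $w\in\R^d$ with $\|w\|_1\le B$, depending continuously on~$\xi$, such that $\ip{w}{\hat a_i}+\xi_i\ge w_0$ holds for all $i\in[n]$, with equality exactly for $i\in I$.
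\end{enumerate}
Then $I$ is a shadow basis for all generic $a_1,\dots,a_n$ with $\|a_i-\hat a_i\|_\infty\le\eps$ for all~$i$. Different sets~$I$ of this kind yield different vertices of the shadow of~$P$.
\end{prop}

\begin{proof}
Map a point $\lambda$ of the standard simplex in $\R^I$ to the weights that the first condition provides for $\nu=\sum_{i\in I}\lambda_i(a_i-\hat a_i)$. By Brouwer's theorem, this map has a fixed point~$\lambda$. It is positive and satisfies $\sum_{i\in I}\lambda_ia_i\in W$.

Similarly, map a vector $w$ with $\|w\|_1\le B$ to the vector that the second condition provides for $\xi_i=\ip{w}{a_i-\hat a_i}$. A fixed point satisfies $\ip{w}{a_i}\ge w_0$, with equality exactly on~$I$. Hence $I$ is a shadow basis.

Finally, $w/w_0$ is a vertex of~$P$ whose set of tight constraints is~$I$. It is the only maximizer over~$P$ of the objective function $\sum_{i\in I}\lambda_ia_i\in W$. Therefore it projects to a vertex of the shadow, and no other point of~$P$ has the same image.
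\end{proof}

\section{Folding Relations}\label{sec:fold}

For a positive integer~$m$, reflections at the points $i/m$ carry every $u\in[0,1]$ to a unique point of $[0,1/m]$. Scaled by~$m$, this point is $\varrho^\star_m(u)=\dist(mu,2\Z)$, the analogue of the canonical preimages in~\cite{KP11}. At the mirror $i/m$ its value is the parity $z(i)\in\{0,1\}$ of~$i$. With $q(u)=u(u-1)$, the function $q(u)-m^{-2}q(\varrho^\star_m(u))$ is affine between consecutive mirrors, which generalizes~\eqref{eq:intro}. This suggests the \emph{folding relation}
\[
\conv\bigl\{\bigl(i/m,\;z(i),\;q(i/m)\bigr):i=0,\dots,m\bigr\}\,,
\]
which relates an input to an output and a height. We chain such relations by equating each output with the next input, and we add up the suitably scaled heights. When this system is written in terms of convex multipliers, its columns are, up to scaling, the points that we define now.

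Let $k=\lfloor d/2\rfloor$ and $k'=\lceil d/2\rceil$, and choose positive integers with
\begin{equation}\label{eq:m}
m_1\ge\dots\ge m_k\ge m_1/2\qquad\text{and}\qquad m_1+\dots+m_k+k'\le n\,.
\end{equation}
Put $M=m_1\cdots m_k$, $\delta_0=1$, and $\delta_j=\delta_{j-1}/m_j$ for $j\in[k]$. Thus $\delta_j$ is the length of the interval that remains after $j$ foldings. The multipliers will be scaled by
\[
\omega_1=\omega_{k+1}=1\,,\qquad\omega_j=\delta_j\quad(2\le j\le k)\,,\qquad\text{with}\quad\bar\omega=\omega_1+\dots+\omega_{k'}\le2k\,.
\]
We name the standard unit vectors of $\R^d$ by $e_1,\dots,e_k,f_2,\dots,f_{k'},h$, we set $e_{k+1}=f_1=0$, and we take $W=\lin\{e_1,h\}$. For $j\in[k]$, the points of \emph{level}~$j$ are
\begin{equation}\label{eq:b}
b_{j,i}=\frac{i}{m_j}\,e_j-\frac{\omega_{j+1}}{\omega_j}\,z(i)\,e_{j+1}+f_j+\frac{\delta_j^2}{\omega_j}\,i(i-m_j)\,h\qquad(i=0,\dots,m_j)\,.
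\end{equation}
If $d$ is odd, there is also a level $k+1$ that consists of the single point $b_{k+1,0}=f_{k+1}$. The configuration $\hat a_1,\dots,\hat a_n$ is formed by the translates
\[
b_{j,i}-o\qquad\text{with}\qquad o=4h+\sum_{j=1}^{k'}\frac{\omega_j}{\bar\omega}f_j\,,
\]
filled up with copies of the origin.

The numbers $\kappa_j=\delta_{j-1}^2/\omega_j$ ($j\in[k]$) are at most one, since $\kappa_1=1$ and $\kappa_j=\delta_{j-1}m_j\le m_j/m_1$ for $j\ge2$. Hence the $h$-coordinate of $b_{j,i}$ lies in $[-\frac14,0]$. As $\omega_{j+1}\le\omega_j$ holds for $j<k$, we find
\begin{equation}\label{eq:norm}
\|\hat a_i\|^2\le1+1+2+(17/4)^2<25\qquad\text{for all }i\in[n]\,.
\end{equation}

Choose $i_j\in\{0,\dots,m_j-1\}$ for every $j\in[k]$, subject only to
\begin{equation}\label{eq:middle}
|2i_k+1-m_k|\le m_k/2\,.
\end{equation}
The points $b_{j,i_j}$ and $b_{j,i_j+1}$ ($j\in[k]$), together with $b_{k+1,0}$ if $d$ is odd, define a $d$-element index set, which we call \emph{admissible}. Condition~\eqref{eq:middle} has at least $\max\{1,\lfloor m_k/2\rfloor\}\ge m_k/3$ solutions, so there are at least $M/3$ admissible sets. We are going to apply Proposition~\ref{prop:crit} to them with
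\[
\eps=\frac{\tau}{200k^2}\quad\text{and}\quad B=8k\,,\qquad\text{where}\quad
\tau=\frac{\delta_k^2}{\omega_k}=\begin{cases}1/M&\text{if }k\ge2\\1/M^2&\text{if }k=1\,.\end{cases}
\]
Note that~\eqref{eq:m} implies
\begin{equation}\label{eq:tau}
m_1\tau\le2\delta_{k-1}\,.
\end{equation}

\begin{prop}\label{prop:primal}
Every admissible set satisfies the first condition of Proposition~\ref{prop:crit}.
\end{prop}

\begin{proof}
We write the total weight of level~$j$ as $\omega_j\alpha_j/\bar\omega$. For $j\in[k]$, let $i_j'$ be the odd and $i_j''$ the even number among $i_j$ and $i_j+1$. We write the weight of $b_{j,i_j'}$ as $\omega_j\beta_j/\bar\omega$, and we put
\[
u_j=\bigl(\beta_ji_j'+(\alpha_j-\beta_j)i_j''\bigr)/m_j\,.
\]
By~\eqref{eq:b}, the weights sum to one and satisfy $\nu+\sum_i\lambda_i\hat a_i\in W$ if and only if
\begin{align*}
\textstyle\sum_{j=1}^{k'}\omega_j(\alpha_j-1)&=0\,,\\
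\omega_j(1-\alpha_j)&=\bar\omega\ip{\nu}{f_j}&&(2\le j\le k')\,,\\
\omega_{j+1}(\beta_j-u_{j+1})&=\bar\omega\ip{\nu}{e_{j+1}}&&(1\le j<k)\,.
\end{align*}
Together with the choice $\beta_k=\alpha_k/2$, these equations determine first all $\alpha_j$ and then $\beta_k,\dots,\beta_1$ as affine functions of~$\nu$. It remains to show that the weights are positive.

The right-hand sides have absolute value at most $\eps'=2k\eps=\tau/(100k)$. Thus we have $|\alpha_1-1|\le k\eps'$, and $|\alpha_j-1|\le\eps'/\omega_j$ for $j\ge2$. Because of $\omega_j\ge\tau$, all $\alpha_j$ are at least $0.99$. This settles the levels $j\ge k$, and so we may assume $k\ge2$.

Let $\mu_j=\min\{\beta_j,\alpha_j-\beta_j\}$ and $\rho_j=\min\{u_j,\alpha_j-u_j\}$. From~\eqref{eq:middle} we get $\rho_k\ge\alpha_k/4\ge1/5$. For $j<k$ we have $\mu_j\ge\rho_{j+1}-|\beta_j-u_{j+1}|-|\alpha_j-\alpha_{j+1}|$, and hence, due to $\delta_j/\omega_{j+1}=m_{j+1}\le m_1$,
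\begin{equation}\label{eq:primalstep}
\delta_j\mu_j\ge\delta_j\rho_{j+1}-\begin{cases}3m_1\eps'&\text{if }j\ge2\\(k+2)m_1\eps'&\text{if }j=1\,.\end{cases}
\end{equation}
If $\mu_j\ge0$, then $i_j+1\ge1$ and $i_j\le m_j-1$ imply $\rho_j\ge\mu_j/m_j$, that is, $\delta_{j-1}\rho_j\ge\delta_j\mu_j$. The losses in~\eqref{eq:primalstep} add up to at most $4km_1\eps'=m_1\tau/25$. By downward induction and~\eqref{eq:tau}, we obtain
\[
\delta_j\mu_j\ge\bigl(\tfrac15-\tfrac2{25}\bigr)\delta_{k-1}>0\qquad\text{for all }j<k\,.\qedhere
\]
\end{proof}

The normal vectors are folded in the same way as the points, and the second proof runs parallel to the first one.

\begin{prop}\label{prop:dual}
Every admissible set satisfies the second condition of Proposition~\ref{prop:crit}.
\end{prop}

\begin{proof}
Let $\|\xi\|_\infty\le B\eps=\tau/(25k)$, and let $\xi_{j,i}$ be the component that belongs to $b_{j,i}$. Starting from $v_{k+1}=0$, we define for $j=k,\dots,1$
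\[
F_j(i)=i(i-m_j)+v_{j+1}z(i)+\frac{\omega_j}{\delta_j^2}\,\xi_{j,i}\qquad\text{and}\qquad v_j=\frac{F_j(i_j+1)-F_j(i_j)}{m_j}\,.
\]
The last term of $F_j(i)$ has absolute value at most $\zeta_j=\omega_jB\eps/\delta_j^2$. Put $\gamma_j=1-|v_{j+1}|-2\zeta_j$. All second differences of $F_j$ are at least $2\gamma_j$. Moreover, $|2i_j+1-m_j|\le m_j-1$ yields $m_j|v_j|\le m_j-\gamma_j$, that is,
\begin{equation}\label{eq:dualstep}
\delta_{j-1}(1-|v_j|)\ge\delta_j\gamma_j=\delta_j(1-|v_{j+1}|)-2\delta_j\zeta_j\,.
\end{equation}

We have $\zeta_k=1/(25k)$, thus $\gamma_k>0$, and~\eqref{eq:middle} gives $|v_k|\le\frac12+2\zeta_k\le\frac35$. For $j<k$, the inequalities $\omega_j/\delta_j\le m_1$ and~\eqref{eq:tau} show $\delta_j\zeta_j\le2\delta_{k-1}/(25k)$. Iterating~\eqref{eq:dualstep}, we find
\[
\delta_j\gamma_j\ge\bigl(\tfrac25-\tfrac4{25}\bigr)\delta_{k-1}>0\qquad\text{for all }j<k\,.
\]
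So, for every $j\in[k]$, we have $|v_j|<1$, and $F_j$ is strictly convex on $\{0,\dots,m_j\}$.

For $w'=h-\sum_{j=1}^k\kappa_jv_je_j$, equation~\eqref{eq:b} yields
\[
\ip{w'}{b_{j,i}}+\xi_{j,i}=\frac{\delta_j^2}{\omega_j}\bigl(F_j(i)-m_jv_j\,i\bigr)\qquad(j\in[k])\,.
\]
By strict convexity, this expression attains its minimum~$c_j$ over level~$j$ exactly at $i_j$ and $i_j+1$. The left-hand side shows $|c_j|\le1+1+\frac14+\frac1{25}<3$. If $d$ is odd, let $c_{k+1}=\xi_{k+1,0}$. Now define
\[
w=w'+\sum_{j=2}^{k'}(c_1-c_j)f_j\qquad\text{and}\qquad w_0=c_1-\ip{w}{o}=\sum_{j=1}^{k'}\frac{\omega_j}{\bar\omega}c_j-4<-1\,.
\]
Both are affine functions of~$\xi$, and we have $\|w\|_1\le1+k+6k\le B$. By construction, $\ip{w}{b_{j,i}-o}+\xi_{j,i}\ge w_0$ holds, with equality exactly on the admissible set. For the copies of the origin, the required inequality is strict because of $\xi_i>-1>w_0$.
\end{proof}

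Combining Propositions~\ref{prop:crit}, \ref{prop:primal}, and~\ref{prop:dual}, we arrive at a statement that does not depend on any model of noise.

\begin{theorem}\label{thm:robust}
Let $m_1,\dots,m_k$ satisfy~\eqref{eq:m}. For all generic $a_1,\dots,a_n$ with $\|a_i-\hat a_i\|_\infty\le\tau/(200k^2)$ for all $i\in[n]$, the polygon $Q\cap W$ has at least $M/3$ edges, and the shadow of~$P$ has at least $M/3$ vertices. Here $\tau=1/M$ if $d\ge4$, and $\tau=1/M^2$ if $d=3$.
\end{theorem}

\section{Gaussian Perturbations}

\subsection{Lower Bounds}\label{sec:lower}

Let
\[
m=\Bigl\lfloor\frac{n-\lceil d/2\rceil}{\lfloor d/2\rfloor}\Bigr\rfloor\qquad\text{and}\qquad T=\frac1{625\,d^2\sigma\sqrt{\ln n}}\,.
\]

\begin{theorem}\label{thm:lower}
If $T\ge1$, then we have $\D(n,d,\sigma)\ge\frac18\min\{m^{\lfloor d/2\rfloor},T\}$ for $d\ge4$, and $\D(n,d,\sigma)\ge\frac18\min\{m,\sqrt T\}$ for $d=3$.
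\end{theorem}

\begin{proof}
Let $T'=T$ for $d\ge4$ and $T'=\sqrt T$ for $d=3$. Start with $m_1=\dots=m_k=1$, and increase $m_1,m_2,\dots,m_k,m_1,\dots$ in turn by one until all of them equal~$m$. Condition~\eqref{eq:m} holds throughout, and each step at most doubles~$M$. Hence one of these choices satisfies $\frac12\min\{m^k,T'\}\le M\le T'$, and thus $\tau\ge1/T$.

By~\eqref{eq:norm}, we may use the means $\bar a_i=\hat a_i/5$. With probability at least $1-nd\cdot n^{-3}\ge\frac34$, all $nd$ coordinates of the noise have absolute value at most $\sigma\sqrt{6\ln n}$. In this case,
\[
\|5a_i-\hat a_i\|_\infty\le12.5\,\sigma\sqrt{\ln n}=\frac1{50d^2T}\le\frac{\tau}{200k^2}\,.
\]
Scaling does not affect~$N$, so Theorem~\ref{thm:robust} gives $\E N\ge M/4$.
\end{proof}

For $d=2\lceil\log_2(1/\sigma)\rceil$ and $n=3d/2$, we have $m=2$ and $m^{d/2}\ge T$. This has the following consequence.

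\begin{cor}\label{cor:few}
For every sufficiently small~$\sigma$, there are $n,d=O(\log(1/\sigma))$ with $\D(n,d,\sigma)\ge\sigma^{-1}\ln^{-3}(1/\sigma)$.
\end{cor}

\subsection{The Upper Bound}\label{sec:upper}

We follow the plan of~\cite{HLZ23}, which refines the perimeter argument of~\cite{KS06,DH20}: most edges are long or have a large exterior angle next to them. As in~\cite{BH25}, we derive this directly from a large slack at one basis and large multipliers at its neighbor. Estimates of the type of Lemma~\ref{lem:sep} appear in~\cite{HLZ23,BH25}, and the idea of shifting a simplex within its hyperplane, used for Lemma~\ref{lem:cent}, is taken from~\cite{DH20}. We prove the versions that we need from scratch.

Fix the means and the plane~$W$. Let $R$ be the largest norm of the orthogonal projection of a point $a_i$ to~$W$, and put
\[
S=1+3\sigma\sqrt{\ln n}\,,\qquad g=\frac{\sigma}{80\,d\ln^{3/2}n}\,,\qquad\eta(r)=\frac{\sigma}{16\,d\sqrt{\ln n}\,(S+r)}\quad(r\ge0)\,.
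\]
A standard Gaussian vector $G\in\R^s$ satisfies
\begin{equation}\label{eq:mgf}
\E\exp(\|G\|^2/4)=2^{s/2}\,.
\end{equation}
For $s=2$, Jensen's inequality thus yields $\E R\le1+2\sigma\sqrt{\ln(2n)}\le S$.

We call a shadow basis~$I$ \emph{separated} if all $a_j$ with $j\notin I$ have distance at least~$g$ from~$H_I$. We call it \emph{central} if $W$ contains a convex combination of the $a_i$ ($i\in I$) in which all weights are at least $\eta(r_I)/d$, where $r_I=\dist(0,H_I\cap W)$. Note that $r_I\le R$ holds, as $H_I\cap W$ contains a point of~$Q$. Let $N_1$ and $N_2$ be the numbers of shadow bases that are not separated and not central, respectively.

\begin{lem}\label{lem:sep}
We have $\E N_1\le\frac14\E N+1$.
\end{lem}

\begin{proof}
Let $\Phi$ and $\phi$ be the standard normal distribution function and density, let $\psi=-\ln\Phi$, and let $K=5\sqrt{\ln n}$. We claim
\begin{equation}\label{eq:hazard}
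\phi(t)/\Phi(t)\le K\psi(t)+1/n\qquad\text{for all }t\in\R\,.
\end{equation}
For $t\ge\sqrt{2\ln n}$, the left-hand side is at most $2\phi(t)\le1/n$. For the other cases we use the standard bounds $\phi(t)/(t+1)\le1-\Phi(t)\le\frac12e^{-t^2/2}$, valid for $t\ge0$. If $0\le t\le\sqrt{2\ln n}$, then the left-hand side of~\eqref{eq:hazard} is at most $2(t+1)(1-\Phi(t))\le K\psi(t)$. If $t<0$, then it is at most $|t|+1\le3(\ln2+t^2/2)\le3\psi(t)$. This proves the claim.

Now fix $I$, condition on the points $a_i$ ($i\in I$), and choose one side of~$H_I$. The probability that all other points lie on this side at distance at least $\sigma s$ from $H_I$ has the form
\[
p(s)=\prod_{j\notin I}\Phi(t_j-s)
\]
with some numbers~$t_j$. By~\eqref{eq:hazard}, the function $\Psi=-\ln p$ satisfies $\Psi'\le K(\Psi+1)$. If $p(0)\ge n^{-d}$, then we have $\Psi(0)+1\le2d\ln n$. Since $Kg/\sigma=1/(16d\ln n)$, it follows that
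\[
\Psi(g/\sigma)-\Psi(0)\le\bigl(e^{Kg/\sigma}-1\bigr)\bigl(\Psi(0)+1\bigr)\le\tfrac14\,.
\]
Hence $p(0)-p(g/\sigma)\le\frac14p(0)+n^{-d}$ holds in every case. Whether $\Delta_I$ meets~$W$ is already decided by the conditioning. Summing over both sides, taking expectations, and summing over~$I$, we obtain $\E N_1\le\frac14\E N+2\binom nd n^{-d}$, and the last term is at most one.
\end{proof}

\begin{lem}\label{lem:cent}
We have $\E N_2\le\frac14\E N+1$.
\end{lem}

\begin{proof}
Fix~$I$. The centroid $c=\frac1d\sum_{i\in I}a_i$ is Gaussian with covariance matrix $(\sigma^2/d)\mathrm{Id}$ and a mean~$\bar c$ of norm at most one. It is independent of the differences $a_i-c$ ($i\in I$) and of the points $a_j$ ($j\notin I$), and we condition on all of these. Almost surely, the differences span a hyperplane~$H$ that meets $W$ in a line. Let $U$ be the orthogonal complement of this line in~$H$. Then we have $\R^d=W\oplus U$, and we write $c=x+u$ with $x\in W$ and $u\in U$. The hyperplane $H_I=x+H$, and with it $\eta=\eta(r_I)$, depends on $x$ only. Furthermore,
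\[
\|u\|=\dist(c,H_I\cap W)\le\|c\|+r_I\,.
\]

Let $A$ be the set of all $c$ with $\|c-\bar c\|\le3\sigma\sqrt{\ln n}$ for which $I$ is a shadow basis. By~\eqref{eq:mgf}, the norm bound fails with probability at most $2^{d/2}n^{-9d/4}\le n^{-d}$. Consider the injective map $\Theta(x+u)=x+(1-\eta)u$. Replacing $c$ by $\Theta(c)$ translates the points $a_i$ ($i\in I$) by $-\eta u$ and preserves~$H_I$. If a convex combination $\sum_{i\in I}\lambda_ia_i$ lies in~$W$, then so does
\[
\sum_{i\in I}\Bigl((1-\eta)\lambda_i+\frac\eta d\Bigr)(a_i-\eta u)=(1-\eta)\sum_{i\in I}\lambda_ia_i+\eta x\,.
\]
Thus $I$ is a central shadow basis whenever the centroid lies in $\Theta(A)$.

On each fiber $x+U$, the map $\Theta$ multiplies volumes by $(1-\eta)^{d-2}\ge1-d\eta\ge1-\frac1{48}$. For $c\in A$ we have $\|u\|\le S+r_I$, hence $\|\eta u\|\le\sigma/(16d\sqrt{\ln n})$. The ratio of the densities at $\Theta(c)$ and at~$c$ is therefore at least
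\[
\exp\Bigl(-\frac d{\sigma^2}\bigl(\|\eta u\|\,\|c-\bar c\|+\tfrac12\|\eta u\|^2\bigr)\Bigr)\ge1-\frac3{16}-\frac1{512}\,.
\]
By Fubini's theorem, the probability of $\Theta(A)$ is at least $\frac34$ times that of~$A$. Consequently,
\[
\Pr[I\text{ is a non-central shadow basis}]\le\tfrac14\Pr[I\text{ is a shadow basis}]+n^{-d}\,,
\]
and summing over~$I$ finishes the proof.
\end{proof}

\begin{prop}\label{prop:count}
For generic points we have $N\le N_1+N_2+2\pi\sqrt{dR/(g\,\eta(R))}$.
\end{prop}

\begin{proof}
Order the shadow bases cyclically according to Remark~\ref{rem:edges}. For a shadow basis~$I$ with successor~$J$, let $\theta_I$ be the exterior angle between their edges, and let $\ell_I$ be the length of $\Delta_J\cap W$. With at most $N_1+N_2$ exceptions, $I$ is separated and $J$ is central. In that case, some point of $\Delta_J\cap W$ puts weight at least $\eta(R)/d$ on a point $a_j$ with $j\notin I$. Its distance from~$H_I$, and thus from the line $H_I\cap W$, is at least $g\,\eta(R)/d$. On the other hand, its distance from this line is at most $\ell_I\sin\theta_I\le\ell_I\theta_I$.

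The angles sum to $2\pi$. The lengths sum to at most $2\pi R$, because $Q\cap W$ is contained in a disc of radius~$R$. The Cauchy--Schwarz inequality gives $\sum_I\sqrt{\ell_I\theta_I}\le2\pi\sqrt R$, which implies the claim.
\end{proof}

We have $dR/(g\,\eta(R))=1280\,d^3\ln^2n\cdot R(S+R)/\sigma^2$ and $\E\sqrt{R(S+R)}\le\E R+S/2\le\frac32S$. Hence Proposition~\ref{prop:count} and the two lemmas yield
\[
\E N\le\tfrac12\E N+2+3\pi\sqrt{1280}\;d^{3/2}\ln n\cdot S/\sigma\,.
\]
As $6\pi\sqrt{1280}<675$ and $S/\sigma\ge3$, we have proved the following.

\begin{theorem}\label{thm:upper}
For all $n>d\ge3$ and $\sigma>0$, we have
\[
\D(n,d,\sigma)\le700\,d^{3/2}\ln n\,\bigl(\sigma^{-1}+3\sqrt{\ln n}\bigr)\,.
\]
\end{theorem}

Together with Corollary~\ref{cor:few}, this answers the question from the Introduction.

\begin{cor}
There is a polynomial~$p$ with $\D(n,d,\sigma)\le p(n,d)\,\sigma^{-\alpha}$ for all $n>d\ge3$ and $0<\sigma\le1$ if and only if $\alpha\ge1$.
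\end{cor}

\subsection{Fixed Dimensions}\label{sec:fixed}

In $\R^3$ there is room for only one folding relation, and Theorem~\ref{thm:lower} gives only the exponent~$\frac12$. No other construction does better.

\begin{prop}\label{prop:three}
For $0<\sigma\le1$, we have $\D(n,3,\sigma)=O(\sigma^{-1/2}\ln^{3/2}n)$.
\end{prop}

\begin{proof}
As $Q$ has fewer than $2n$ facets, we may assume $\sigma\ge n^{-2}$. We regard $y_i\in\R\setminus\{0\}$ as the height of $a_i$ over~$W$. Each shadow basis can be written as $I=\{p,q,r\}$, where $a_p$ lies on one side of~$W$, the points $a_q$ and $a_r$ lie on the other side, and $|y_r|\le|y_q|$. Let $s_I(t)$ be the length of the section of $\Delta_I$ at height~$t$, and let $\ell_I=s_I(y_r)$.

The second facet of~$Q$ that contains $a_p$ and $a_q$ belongs to a neighboring shadow basis~$J$ with $r\notin J$. Let $\theta_I$ be the exterior angle between the edges of $I$ and~$J$. The sections of $H_I$ and $H_J$ at height $y_r$ are parallel to these edges, and the section of $\Delta_I$ at this height joins $a_r$ to a point of~$H_J$. If $J$ is separated, we thus have $\ell_I\theta_I\ge\ell_I\sin\theta_I\ge g$. Every~$J$ and every exterior angle occurs for at most two bases~$I$. Hence the Cauchy--Schwarz inequality gives
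\begin{equation}\label{eq:three}
N\le2N_1+\Bigl(\frac{4\pi}{g}\sum_I\ell_I\Bigr)^{1/2}.
\end{equation}

By concavity, $s_I(t)\ge\ell_I\,t/y_r$ holds for all $t$ between $0$ and~$y_r$. So the integral of $s_I(t)/|t|$ over the interval between $y_r/2$ and $y_r$ is at least $\ell_I/2$. For almost every~$t$, the sum $\sum_Is_I(t)$ is at most the perimeter of the section of~$Q$ at height~$t$, hence at most $2\pi R$. Integrating over both signs of~$t$, we find
\[
\sum_I\ell_I\le8\pi R\Lambda\qquad\text{with}\qquad\Lambda=\ln\frac{2\max_i|y_i|}{\min_i|y_i|}\,.
\]
We have $\E\max_i|y_i|\le S$ by~\eqref{eq:mgf}, and $\Pr[\min_i|y_i|\le t]\le nt/\sigma$ for all $t>0$. This implies $\E\Lambda\le\ln(2S)+\ln(n/\sigma)+1=O(\ln n)$. From~\eqref{eq:three} and Lemma~\ref{lem:sep} we conclude
\[
\E N\le4+2\sqrt{32\pi^2\,\E R\;\E\Lambda/g}\,,
\]
and $\E R\le S=O(\sqrt{\ln n})$ yields the claim.
\end{proof}

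\begin{theorem}\label{thm:fixed}
For every $d\ge3$ there are constants $c_d,C_d>0$ such that, for all $n>d$ and $0<\sigma\le1$,
\[
\frac{c_d}{\sqrt{\ln n}}\,V\le\D(n,d,\sigma)\le C_d\ln^{3/2}n\cdot V\qquad\text{with}\quad
V=\begin{cases}\min\{n,\sigma^{-1/2}\}&\text{if }d=3\\\min\{n^{\lfloor d/2\rfloor},\sigma^{-1}\}&\text{if }d\ge4\,.\end{cases}
\]
\end{theorem}

\begin{proof}
By the upper bound theorem~\cite{McM70}, $Q$ has $O(n^{\lfloor d/2\rfloor})$ facets. Thus the second inequality follows from Theorem~\ref{thm:upper} and Proposition~\ref{prop:three}. If $T\ge1$, the first one follows from Theorem~\ref{thm:lower}. If $T<1$, then $V\le625d^2\sqrt{\ln n}$, and it suffices to bound $\D(n,d,\sigma)$ from below by a positive number that depends only on~$d$. To this end, let all means be zero. By symmetry under sign changes, the coefficients of the linear dependence among $y_1,\dots,y_{d-1}$ have equal signs with probability $2^{2-d}$. In this event, $W$ meets~$Q$.
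\end{proof}

\section{Conclusions}\label{sec:concl}

Chains of reflections produce shadows that are as resistant to Gaussian noise as any shadow can be, up to factors polynomial in $d$ and $\log n$. Two questions remain.

First, our bounds do not match in these factors. The coefficient of $\sigma^{-1}$ has order $d^{-2}\ln^{-1/2}n$ in Theorem~\ref{thm:lower} and $d^{3/2}\ln n$ in Theorem~\ref{thm:upper}. The construction treats the noise as an adversary, whereas noise alone already creates many edges in high dimensions~\cite{Bor87}. Can the two effects be combined?

Second, we have only considered projections to planes. For linear programs with $r$ parameters in the objective function, one projects to a subspace of dimension $r+1$, and it is natural to ask whether the exponent of $1/\sigma$ then equals~$r$. The counting argument of Proposition~\ref{prop:count} uses the cyclic order of the edges, so an upper bound would need a replacement for it.

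\end{document}
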